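\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Eigenfunctions and null controllability]{The fractional and fractional-logarithmic Laplacians:\\ eigenfunctions and null controllability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the operators $\partial_s^k(-\Delta)^s$ with zero exterior condition on an arbitrary bounded open subset of $\R^n$. They include the fractional, the logarithmic and the fractional-logarithmic Laplacian. We prove that the associated heat equation is null controllable from every space-time set of positive measure if and only if $s>\frac12$, or $s=\frac12$ and $k\ge2$. For the fractional Laplacian this solves the interior null controllability problem in all dimensions, with no condition on the domain or on the position of the control.

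We also prove the sharp Donnelly--Fefferman lower bound for Dirichlet eigenfunctions and the upper bound in Yau's nodal conjecture on compact subsets. On $C^{1,1}$ domains we obtain, for $s>0$, the Lebeau--Robbiano spectral inequality up to a logarithm in the exponent.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main results}

Dirichlet problems for nonlocal operators have been studied intensively over the last two decades. The model is the \emph{fractional Laplacian} $(-\Delta)^s$, $0<s<1$, whose Fourier symbol is $|\xi|^{2s}$. Its derivative with respect to the order at $s=0$ is the \emph{logarithmic Laplacian} of Chen and Weth \cite{CW}. Its derivative at $s\in(0,1)$ is the \emph{fractional-logarithmic Laplacian} $(-\Delta)^{s+\Log}$ of Chen, Chen and Hauer \cite{CCH}, who constructed its Dirichlet spectrum and proved Weyl's law for it. Boundary regularity and the Faber--Krahn problem were then treated in \cite{CCH2,CCHua}.

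This paper concerns the eigenfunctions, and asks how small they can be on a given subset of the domain. For the Laplacian there are two classical answers. Donnelly and Fefferman \cite{DF} showed that a normalized eigenfunction of frequency $\mu$ has mass at least $e^{-C\mu}$ on any fixed ball. In the analytic case they deduced that its nodal set has measure at most $C\mu$. The same lower bound holds for sums of eigenfunctions \cite{LR,JL}. This \emph{spectral inequality} implies that the heat equation can be driven to zero by a control acting on any open set \cite{LR}, and even on a set of positive measure \cite{AE,AEWZ}.

For fractional powers of the Dirichlet Laplacian the eigenfunctions do not change, and the threshold for null controllability is $s>\frac12$; see \cite{MZ,Mi}, and \cite{DM} for logarithmic corrections. The exterior Dirichlet problem is different, since its eigenfunctions solve no local equation. On an interval, Biccari and Hern\'andez-Santamar\'ia \cite{BH} obtained the same threshold from Kwa\'snicki's eigenvalue asymptotics \cite{Kw}; see \cite{WZ} for exterior controls. For $n\ge2$, Biccari, Warma and Zuazua \cite{BWZ1,BWZ2} treated controls acting near or on the boundary of a regular domain. To our knowledge the case of a general control region, raised in \cite{BWZ1}, has remained open. Our main result, Theorem~\ref{thm:control}, settles it.

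We treat all the operators above together. Throughout the paper,
\[
n\ge1,\qquad 0\le s<1,\qquad k\in\{0,1,2,\dots\},\qquad (s,k)\neq(0,0),
\]
and $L=\partial_s^k(-\Delta)^s$ is the Fourier multiplier with symbol $a(|\xi|)$, where
\[
a(r):=r^{2s}(\ln r^2)^k .
\]
Let $\Omega\subset\R^n$ be \emph{any} nonempty bounded open set. Functions on $\Omega$ are extended by zero, $\widehat u$ is the unitary Fourier transform, and $\|\cdot\|$ is the norm of $L^2(\R^n)$. The form
\[
\cE(u,u):=\int_{\R^n}a(|\xi|)|\widehat u|^2\,d\xi\quad\text{on}\quad
\cH_0(\Omega):=\Big\{u\in L^2(\Omega):\int_{\R^n}|a(|\xi|)|\,|\widehat u|^2\,d\xi<\infty\Big\}
\]
is closed and bounded below. It defines a self-adjoint operator $L_\Omega$ with compact resolvent, and $L_\Omega u=Lu$ in $\mathcal D'(\Omega)$. For $k=1$ and $s>0$ this is the operator of \cite{CCH}. For $\mu\ge2$ we set
\[
\cV_\mu:=\operatorname{span}\{\phi:\ L_\Omega\phi=\lambda\phi,\ \lambda\le a(\mu)\}.
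\]
Constants $C,c>0$ may change from line to line. They never depend on $\mu$ or on the functions being estimated.

Our first result is a unique continuation estimate.

\begin{theorem}\label{thm:ucp}
Let $\omega\subset\R^n$ be open and nonempty. There is $C$ such that for all $u\in L^2(\Omega)$ and $\mu\ge2$,
\begin{equation}\label{eq:ucp}
\|\widehat u\|_{L^2(B_\mu)}\le e^{-\mu}\|u\|+e^{C\mu}\big(\|u\|_{L^2(\omega)}+\|Lu\|_{H^{-2}(\omega)}\big).
\end{equation}
If $u\in\cH_0(\Omega)$ and $\cE(u,u)\le a(\mu)\|u\|^2$, then
\begin{equation}\label{eq:ucp2}
\|u\|\le e^{C\mu}\big(\|u\|_{L^2(\omega)}+\|Lu\|_{H^{-2}(\omega)}\big).
\end{equation}
\end{theorem}

The implication $u=Lu=0$ in $\omega\Rightarrow u=0$ goes back to Riesz \cite{Ri} and Ghosh, Salo and Uhlmann \cite{GSU} for the fractional Laplacian. For the logarithmic Laplacian it is due to Chen, Hauer and Weth \cite{CHW}. For $k=0$, Theorem~\ref{thm:ucp} is a precise form of the logarithmic stability estimates of R\"uland and Salo \cite{RS}; see also \cite{GR}. The exponent $C\mu$ is what the applications below require.

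Next, we turn to sums of eigenfunctions.

\begin{theorem}\label{thm:spec}
Let $E\subset\Omega$ be measurable with $|E|>0$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item For all $\mu\ge2$ and $u\in\cV_\mu$,
\[
\|u\|\le e^{C\mu}\big(\|u\|_{L^1(E)}+\|L_\Omega u\|_{L^1(E)}\big).
\]
\item If $s>0$ and $\Omega$ is connected with $C^{1,1}$ boundary, then for all $\mu\ge2$ and $u\in\cV_\mu$,
\[
\|u\|\le e^{C\mu\ln\mu}\|u\|_{L^1(E)}.
\]
\end{enumerate}
\end{theorem}

For a single eigenfunction we obtain sharp bounds on every bounded open set, connected or not. Related estimates for spectral powers on closed manifolds are in \cite{Ru}.

\begin{theorem}\label{thm:nodal}
Let $E\subset\Omega$ have positive measure and let $K\subset\Omega$ be compact. Every eigenfunction $\phi$ of $L_\Omega$ with eigenvalue at most $a(\mu)$, $\mu\ge2$, satisfies
\[
\|\phi\|\le e^{C\mu}\|\phi\|_{L^1(E)}\qquad\text{and}\qquad
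\mathcal H^{n-1}\big(\{\phi=0\}\cap K\big)\le C\mu .
\]
In both estimates the order $\mu$ is attained when $\Omega$ is a ball and $n\ge2$.
\end{theorem}

Finally, let $T>0$, let $D\subset\Omega\times(0,T)$ be measurable, and consider
\begin{equation}\label{eq:heat}
\begin{cases}
\partial_tu+Lu=f\,\mathbf 1_D&\text{in }\Omega\times(0,T),\\
u=0&\text{in }(\R^n\setminus\Omega)\times(0,T),\\
u(0)=u_0\in L^2(\Omega).
\end{cases}
\end{equation}
Solutions are understood through the semigroup $e^{-tL_\Omega}$. The decisive condition is
\begin{equation}\label{eq:muntz}
\int_2^\infty\frac{dr}{a(r)}<\infty,\qquad\text{that is,}\qquad s>\tfrac12,\quad\text{or}\quad s=\tfrac12\text{ and }k\ge2 .
\end{equation}

\begin{theorem}\label{thm:control}
\begin{enumerate}[label=\textup{(\roman*)}]
\item Assume \eqref{eq:muntz} and $|D|>0$. For every $u_0\in L^2(\Omega)$ there is $f\in L^\infty(D)$ such that $u(T)=0$ and $\|f\|_\infty\le C_D\|u_0\|$.

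If $D=E\times(0,T)$ and $T\le1$, one may take $C_D=e^{C\mu}$ for any $\mu\ge2$ with $\int_\mu^\infty dr/a(r)\le cT$. Here $C$ and $c$ do not depend on $T$.
\item Assume that \eqref{eq:muntz} fails and that $D\cap(B\times(0,T))=\emptyset$ for some open ball $B\subset\Omega$. Then there is $u_0\in C_c^\infty(\Omega)$ such that $u(T)\ne0$ for every $f\in L^2(D)$.
\end{enumerate}
\end{theorem}

\begin{remark}
(i) For $s>\frac12$ the cost is at most $\exp(CT^{-1/(2s-1)})$ for $(-\Delta)^s$, and at most $\exp\big(C(T\ln\frac eT)^{-1/(2s-1)}\big)$ for $(-\Delta)^{s+\Log}$. At $s=\frac12$, null controllability fails in every time for both operators, but holds for the second derivative in the order. Negative results on the line and the circle are due to Koenig \cite{Ko}.

(ii) Two questions are left open. We do not know whether $\ln\mu$ can be removed from Theorem~\ref{thm:spec}(ii), nor whether the nodal bound holds up to $\partial\Omega$.
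\end{remark}

The proofs use no Carleman estimate at the boundary. Nonlocality lets us propagate smallness from $\omega$ to a parallel copy of $\R^n$ in $\R^{n+1}$, where the low frequencies of $u$ can be read off and $\partial\Omega$ plays no role. The equation \eqref{eq:heat} supplies the second datum $Lu$ in \eqref{eq:ucp2}, as in the approximation theory of \cite{RS2}. The control is then built by the Lebeau--Robbiano iteration, and measurable sets are handled by analyticity as in \cite{AE,AEWZ}.

Section~2 collects representation formulas and basic estimates. Section~3 proves Theorem~\ref{thm:ucp}. Section~4 proves Theorems~\ref{thm:spec} and~\ref{thm:nodal}, and Section~5 proves Theorem~\ref{thm:control}.

\section{Representation Formulas and Basic Estimates}

\subsection{Resolvent Representation}
Put $\Psi(w):=w^s(\ln w)^k$ on $\C\setminus(-\infty,0]$. Then $a(\zeta)=\Psi(\zeta^2)$ is holomorphic for $\Re\zeta>0$, with boundary values
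\[
a(i\kappa)=\kappa^{2s}e^{i\pi s}(2\ln\kappa+i\pi)^k,\qquad \kappa>0 .
\]
Set $\rho(\kappa):=\frac2\pi\kappa\Im a(i\kappa)$. For some $\kappa_0>0$,
\begin{equation}\label{eq:rho}
|\rho(\kappa)|\le C\kappa^{1+2s}(1+|\ln\kappa|)^k\quad(\kappa>0),\qquad \rho(\kappa)\ge1\quad(\kappa\ge\kappa_0).
\end{equation}
Since $s<1$, Cauchy's formula in the slit plane gives
\begin{equation}\label{eq:stieltjes}
\frac{\Psi(t)-\Psi(w)}{t-w}=\int_0^\infty\frac{\rho(\kappa)\,d\kappa}{(\kappa^2+t)(\kappa^2+w)} .
\end{equation}
Moreover, by \eqref{eq:rho},
\begin{equation}\label{eq:abs}
\int_0^\infty\frac{|\rho(\kappa)|\,d\kappa}{(\kappa^2+t)(\kappa^2+1)}\le C(1+|\ln t|)^{k+1},\qquad t>0 .
\end{equation}
Let $v\in L^2$ have compact support, so that $\widehat v$ is bounded. Take $w=1$ and $t=|\xi|^2$ in \eqref{eq:stieltjes}, and test against functions supported away from $v$. By \eqref{eq:abs} and Fubini's theorem,
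\begin{equation}\label{eq:offdiag}
Lv=-\int_0^\infty\rho(\kappa)\,(\kappa^2-\Delta)^{-1}v\,d\kappa\qquad\text{outside }\operatorname{supp}v .
\end{equation}

For $\Re\kappa>0$, the kernel of $(\kappa^2-\Delta)^{-1}$ is $G_\kappa(|x|)$, where
\[
G_\kappa(\varrho)=(2\pi)^{-n/2}(\kappa/\varrho)^{\frac n2-1}K_{\frac n2-1}(\kappa\varrho).
\]
We use the standard asymptotics of the Bessel function $K_\nu$ in $|\arg|\le\pi$. For $|\kappa|\ge1$, $\Re\varrho>0$ and $j\le2$ they give
\begin{equation}\label{eq:bessel}
|\partial_\varrho^jG_\kappa(\varrho)|\le C|\kappa|^C(1+|\varrho|^{-1})^C(1+|\varrho|)^{-\frac{n-1}2}e^{-\Re(\kappa\varrho)} .
\end{equation}
They also give $|G_\kappa(\varrho)|\le C/\kappa$ for $0<\kappa\le1$, locally uniformly in $\Re\varrho>0$. Finally, $G_\kappa(\varrho)\ge c\kappa^{-1}e^{-\kappa\varrho}$ for $\kappa\ge1$, locally uniformly in $\varrho>0$.

For $z\in\C^n$ and $y\in\R^n$, let $\varrho(z,y)$ be the principal square root of $\sum_j(z_j-y_j)^2$.

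\begin{lemma}\label{lem:dist}
One has $|\Im\varrho(z,y)|\le|\Im z|$. If $|z|\le|y|/4$, then $\Re\varrho\ge|y|/2$. If $z=\zeta e$ with $e\in\mathbb S^{n-1}$, $\zeta\in\C$ and $|\zeta|<|y|$, then $\Re\varrho\ge|y|-|\zeta|$.
\end{lemma}

\begin{proof}
First, $2(\Im\varrho)^2=|\varrho^2|-\Re\varrho^2\le2|\Im z|^2$. In the second case, $(\Re\varrho)^2\ge\Re\varrho^2\ge\frac7{16}|y|^2$.

In the third case, $\varrho^2=|y|^2w_1w_2$ with $w_1=1-\zeta/p$, $w_2=1-\zeta/\bar p$ and $|p|=|y|$. Since $\ln\cos$ is concave on $(-\frac\pi2,\frac\pi2)$,
\[
\Re\sqrt{w_1w_2}\ge(\Re w_1\,\Re w_2)^{1/2}\ge1-|\zeta|/|y| .\qedhere
\]
\end{proof}

\subsection{Propagation of Smallness and Frequency Localization}
We use the following known result. When $K$ is a small real ball it is the theorem of Vessella \cite{Ve}; see also \cite{AE}. The general case follows from the two-constants theorem along a chain of balls.

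\begin{lemma}\label{lem:small}
Let $\mathcal O\subset\C^n$ be open and connected, $K\subset\mathcal O$ compact, and $\gamma>0$. There are $C$ and $\theta\in(0,1)$ such that
\[
\sup_K|F|\le C\|F\|_{L^1(E)}^\theta\big(\sup_{\mathcal O}|F|\big)^{1-\theta}
\]
for every bounded holomorphic $F$ on $\mathcal O$ and every measurable $E\subset K\cap\R^n$ with $|E|\ge\gamma$.
\end{lemma}

If $u$ is supported in a fixed bounded set, then $\|\widehat u\|_\infty\le C\|u\|$. As $a(|\xi|)$ is locally square integrable, it follows that
\begin{equation}\label{eq:C0}
\int_{|\xi|\le1}|a(|\xi|)|\,|\widehat u|^2\,d\xi\le C_0\|u\|^2,\qquad \|Lu\|_{H^{-2}(\R^n)}\le C\|u\| .
\end{equation}
Thus $L_\Omega\ge-C_0$, and $L_\Omega$ has norm at most $C\mu^2$ on $\cV_\mu$. The function $a$ is increasing on $[1,\infty)$, and $a(\beta\mu)-a(\mu)\to\infty$ as $\beta\to\infty$, uniformly in $\mu\ge2$. We fix $\beta\ge1$ so large that, for all $\mu\ge2$,
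\begin{equation}\label{eq:beta}
a(\beta\mu)\ge a(\mu)+C_0+1,\qquad 4a(\beta\mu)\le e^{2\beta\mu}.
\end{equation}
If $s>0$, we also require $a(\beta\mu)\ge2(a(\mu)+C_0)$.

\begin{lemma}\label{lem:freq}
If $u\in\cH_0(\Omega)$ and $\cE(u,u)\le a(\mu)\|u\|^2$, then $\|\widehat u\|^2_{L^2(B_{\beta\mu})}\ge\|u\|^2/a(\beta\mu)$. If $s>0$, the left side is also at least $\frac12\|u\|^2$. Moreover, $\dim\cV_\mu\le C\mu^{n+2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:C0},
\[
a(\beta\mu)\int_{|\xi|>\beta\mu}|\widehat u|^2\,d\xi\le(a(\mu)+C_0)\|u\|^2,
\]
which gives the first two claims. For an orthonormal basis $(\phi_j)$ of $\cV_\mu$, Bessel's inequality gives $\sum_j|\widehat\phi_j(\xi)|^2\le(2\pi)^{-n}|\Omega|$. Integrating over $B_{\beta\mu}$ gives the last claim.
\end{proof}

\section{Quantitative Unique Continuation}

We first consider functions that vanish near the point of observation.

\begin{proposition}\label{prop:anti}
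Let $0<r<R$, and let $E\subset B_{r/8}$ have positive measure. There is $C$ such that every $v\in L^2$ supported in $\{r\le|x|\le R\}$ satisfies
\[
\|\widehat v\|_{L^2(B_\mu)}\le e^{-\mu}\|v\|+e^{C\mu}\|Lv\|_{L^1(E)},\qquad\mu\ge2 .
\]
\end{proposition}

\begin{proof}
Assume first that $v$ is real and $\|v\|=1$, and put $\varepsilon:=\|Lv\|_{L^1(E)}$. Call a quantity $Q_m\ge0$, depending on $v$ and on an integer $m$, \emph{negligible} if for every $\delta>0$ there is $M$, independent of $v$, such that
\[
m\ge M\quad\text{and}\quad\varepsilon\le e^{-Mm}\qquad\Longrightarrow\qquad Q_m\le\delta^m .
\]
This property is preserved by sums, by fixed positive powers and by multiplication by $C^m$. We show that $\|\widehat v\|_{L^2(B_m)}$ is negligible.

\smallskip\noindent\emph{Step 1: an extension in one more variable.}
Let $Y(\kappa,\cdot):=(\kappa^2-\Delta)^{-1}v$. By Lemma~\ref{lem:dist} and the bounds on $G_\kappa$, it is holomorphic in $\{|z|<r/4\}$, and there
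\[
|Y(\kappa,z)|\le C\kappa^{-1}e^{-\kappa r/4},\qquad\kappa>0 .
\]
Hence
\[
U(z,t):=\int_0^\infty\cos(\kappa t)\,Y(\kappa,z)\rho(\kappa)\,d\kappa
\]
is holomorphic and bounded by $C$ for $|z|<r/4$, $|\Im t|<r/8$. By \eqref{eq:offdiag}, $U(\cdot,0)=-Lv$. Lemma~\ref{lem:small} therefore gives $|U(z,0)|\le C\varepsilon^\theta$ for $|z|\le r/5$.

Since $\Delta Y=\kappa^2Y$ in $B_r$, we have $\partial_t^{2j}U(x,0)=(-\Delta)^jU(x,0)$. For real $|x|\le r/8$, Cauchy's estimates bound this by $C^{j+1}(2j)!\,\varepsilon^\theta$. As $U$ is even in $t$, it follows that $|U(x,t)|\le C\varepsilon^\theta$ for $|t|\le c$. We apply Lemma~\ref{lem:small} again, now in $t$. For each $b\ge1$ there are $C_b,\theta_b>0$ such that
\begin{equation}\label{eq:U}
|U(x,t)|\le C_b\varepsilon^{\theta_b},\qquad|x|\le r/8,\quad|t|\le b .
\end{equation}

\smallskip\noindent\emph{Step 2: positivity of $\rho$.}
Let $\Gamma$ be the fundamental solution of $-\Delta$ in $\R^{n+1}$. For $m\ge1$ put
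\[
V_m(x,t):=(-1)^m\int_{\R^n}\partial_t^{2m}\Gamma(x-y,t)\,v(y)\,dy .
\]
The gradient of $\Gamma$ is holomorphic and $O(|X|^{-n})$ in the complex ball of radius $|X|/4$ about each real $X\ne0$. So Cauchy's estimates give
\begin{align}
|V_m(x,t)|&\le C^m(2m)!\,(1+|t|)^{-2m},&&|x|\le r/8,\ t\in\R,\label{eq:V1}\\
|V_m(z,1)|&\le C^m(2m)!\,(1+|z|)^{-2m},&&z\in\C^n,\ |\Im z|<\tfrac1{10}.\label{eq:V2}
\end{align}
The partial Fourier transform of $\Gamma$ in $t$ is $G_{|\kappa|}$. Thus, for $|x|\le r/8$,
\begin{equation}\label{eq:VF}
\begin{gathered}
V_m(x,t)=\frac1\pi\int_0^\infty\kappa^{2m}\cos(\kappa t)Y(\kappa,x)\,d\kappa,\\
\kappa^{2m}Y(\kappa,x)=\int_\R\cos(\kappa t)V_m(x,t)\,dt .
\end{gathered}
\end{equation}
We multiply the second identity by $Y\rho$ and integrate in $\kappa$:
\[
\int_0^\infty\kappa^{2m}Y(\kappa,x)^2\rho(\kappa)\,d\kappa=\int_\R U(x,t)V_m(x,t)\,dt .
\]
By \eqref{eq:U} and \eqref{eq:V1}, the right side is at most $C^m(2m)!\,(C_b\varepsilon^{\theta_b}+b^{-m})$, with $C$ independent of $b$. Choosing first $b$ and then $M$, we see that its modulus divided by $(2m)!$ is negligible.

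The range $\kappa\le\kappa_0$ contributes at most $C^m$, with or without the factor $\rho$, and $C^m/(2m)!$ is negligible. Since $\rho\ge1$ for $\kappa\ge\kappa_0$, the quantity
\[
Q_m:=\frac1{(2m)!}\sup_{|x|\le r/8}\int_0^\infty\kappa^{2m}Y(\kappa,x)^2\,d\kappa
\]
is negligible. By \eqref{eq:VF} and the Cauchy--Schwarz inequality with weight $1+\kappa^2$,
\[
\sup_{|x|\le r/8}|V_m(x,1)|^2\le(4m+2)!\,(Q_{2m}+Q_{2m+1}).
\]
As $(4m+2)!\le C^m((2m)!)^2$, the quantity $\sup_{B_{r/8}}|V_m(\cdot,1)|/(2m)!$ is negligible.

\smallskip\noindent\emph{Step 3: the hyperplane $t=1$.}
By \eqref{eq:V2} and Lemma~\ref{lem:small}, $\|V_m(\cdot,1)\|_{L^2(B_b)}/(2m)!$ is negligible for each fixed $b\ge1$. By \eqref{eq:V2}, the corresponding quantity on $\R^n\setminus B_b$ is at most $(C/b)^m$ for $m\ge n$. Hence $\|V_m(\cdot,1)\|/(2m)!$ is negligible. Taking the Fourier transform in $x$,
\[
|\widehat V_m(\xi,1)|=\tfrac12|\xi|^{2m-1}e^{-|\xi|}|\widehat v(\xi)|\ge c^m(2m)!\,|\widehat v(\xi)|\qquad\text{for }m\le|\xi|\le2m .
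\]
So $\|\widehat v\|_{L^2(m\le|\xi|\le2m)}$ is negligible. The entire function $\zeta\mapsto\widehat v(m\zeta)$ is bounded by $C^m$ on $\{|\zeta|<3\}$. Lemma~\ref{lem:small}, applied with the real annulus $1\le|\zeta|\le2$, shows that $\|\widehat v\|_{L^2(B_m)}$ is negligible.

Take $\delta=e^{-1}$. Whether or not $\varepsilon\le e^{-Mm}$, we obtain
\[
\|\widehat v\|_{L^2(B_m)}\le e^{-m}+e^{Mm}\varepsilon\qquad\text{for }m\ge M .
\]
It remains to choose $m=\lceil\mu+M\rceil+1$ and, for complex $v$, to treat the real and imaginary parts separately.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:ucp}]
We may assume that $B_r\subset\omega$. Put
\[
v:=u\mathbf 1_{\{|x|\ge r\}},\qquad \eta:=\|u\|_{L^2(\omega)}+\|Lu\|_{H^{-2}(\omega)} .
\]
Then $\|u-v\|\le\eta$, so $\|Lv\|_{H^{-2}(B_r)}\le C\eta$ by \eqref{eq:C0}. By Step~1 above, $\|Lv\|_{H^2(B_{r/5})}\le C\|u\|$. Multiplying by a cutoff and interpolating, we get
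\[
\|Lv\|_{L^1(B_{r/8})}\le C(\eta\|u\|)^{1/2}.
\]
Proposition~\ref{prop:anti}, applied with $\mu+1$, and Young's inequality give \eqref{eq:ucp}.

For \eqref{eq:ucp2}, apply \eqref{eq:ucp} with $\beta\mu$ in place of $\mu$. By Lemma~\ref{lem:freq} its left side is at least $a(\beta\mu)^{-1/2}\|u\|$. By \eqref{eq:beta} the term $e^{-\beta\mu}\|u\|$ can be absorbed.
\end{proof}

\section{The Dirichlet Eigenvalue Problem}

\subsection{Holomorphic Extension of Eigenfunctions}

\begin{lemma}\label{lem:hol}
Let $r>0$. There is $C$ such that the following holds whenever $B_r(x_0)\subset\Omega$, $u\in\cV_\mu$ and $\|u\|\le1$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The function $u$ extends holomorphically to $\{|z-x_0|<r/8\}$, where $|u|\le e^{C\mu}$.
\item For $e\in\mathbb S^{n-1}$, the function $\zeta\mapsto u(x_0+\zeta e)$ extends holomorphically to $\{|\zeta|<r\}$. For $0<d\le r/2$ and $|\zeta|\le r-d$,
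\[
|u(x_0+\zeta e)|\le C(\mu/d)^Ce^{C\mu|\Im\zeta|}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $x_0=0$. Since $\dim\cV_\mu\le C\mu^{n+2}$, it suffices to treat a normalized eigenfunction $\phi$ with eigenvalue $\lambda\in[-C_0,a(\mu)]$. The distribution $g:=(L-\lambda)\phi$ vanishes in $\Omega$, and $\|g\|_{H^{-2}}\le C\mu^2$.

Let $W:=(\beta\mu)^2$. For $|w|\ge W$ we have $|\Psi(w)|\ge a(|w|^{1/2})$, so $|\Psi(w)-\lambda|\ge1$ by \eqref{eq:beta}. We apply Cauchy's formula to $(\Psi-\lambda)^{-1}$ in $\{|w|>W\}\setminus(-\infty,-W]$ and substitute $w=-\kappa^2$. This yields
\[
\frac{\mathbf 1_{\{t>W\}}}{\Psi(t)-\lambda}=\int\frac{d\sigma(\kappa)}{\kappa^2+t},\qquad t>0,\quad t\ne W .
\]
Here $\sigma$ is a complex measure on the semicircle $\{|\kappa|=\beta\mu,\ \Re\kappa>0\}$ and the ray $[\beta\mu,\infty)$, with $|d\sigma|\le C|\kappa||d\kappa|$. On the ray its density has modulus $|\rho(\kappa)|/|a(i\kappa)-\lambda|^2$, so $\int|\kappa|^{-2}|d\sigma|<\infty$. Thus $\int|\kappa^2+t|^{-1}|d\sigma|$ is bounded apart from a logarithmic singularity at $t=W$. Fubini's theorem then gives, in the sense of distributions,
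\[
\phi=\phi_0+\int(\kappa^2-\Delta)^{-1}g\,d\sigma(\kappa),\qquad\widehat{\phi_0}:=\mathbf 1_{B_{\beta\mu}}\widehat\phi .
\]
The function $\phi_0$ is entire, and $|\phi_0(z)|\le C\mu^{n/2}e^{\beta\mu|\Im z|}$.

Let $\chi$ be a cutoff equal to $0$ for $|y|\le r-d/2$ and to $1$ for $|y|\ge r-d/4$, with $|\nabla^j\chi|\le Cd^{-j}$ for $j\le2$. For real $z\in B_{r-d}$,
\[
(\kappa^2-\Delta)^{-1}g(z)=\big\langle g,\ \chi\,G_\kappa(\varrho(z,\cdot))\big\rangle .
\]
Now let $z=\zeta e$ with $|\zeta|\le r-d$, or let $|z|<r/8$ and $d=r/2$. By Lemma~\ref{lem:dist}, on the support of $\chi$ we have $\Re\varrho\ge cd(1+|y|)$ and $|\Im\varrho|\le|\Im z|$. Hence \eqref{eq:bessel} gives
\[
\|\chi\,G_\kappa(\varrho(z,\cdot))\|_{H^2}\le C(|\kappa|/d)^C(\Re\kappa)^{-1/2}e^{-cd\Re\kappa}\,e^{|\Im\kappa||\Im z|}.
\]
The integral of the right side against $|d\sigma|$ is at most $C(\mu/d)^Ce^{\beta\mu|\Im z|}$. So the representation of $\phi$ extends holomorphically, with the stated bounds.
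\end{proof}

Suppose that $B_r(x_0)\subset\Omega$, and let $B:=B_{r/16}(x_0)$ and $\gamma>0$. Lemmas~\ref{lem:hol}(i) and~\ref{lem:small} give
\begin{equation}\label{eq:interp}
\|u\|_{L^2(B)}\le e^{C\mu}\|u\|_{L^1(E)}^\theta\|u\|^{1-\theta},\qquad u\in\cV_\mu,\quad|E\cap B|\ge\gamma,
\end{equation}
where $C$ and $\theta$ depend on $E$ only through $\gamma$.

\subsection{Spectral Inequalities and Nodal Sets}

\begin{proof}[\bf Proof of Theorem~\ref{thm:spec}]
(i) Choose $B$ as above with $|E\cap B|>0$. Apply \eqref{eq:interp} to $u$ and to $L_\Omega u\in\cV_\mu$, and insert the results in \eqref{eq:ucp2} with $\omega=B$. This gives
\[
\|u\|\le e^{C\mu}\big(\|u\|_{L^1(E)}+\|L_\Omega u\|_{L^1(E)}\big)^\theta\|u\|^{1-\theta},
\]
and (i) follows.

(ii) Let $\|u\|=1$, and let $S:=\{x\in\Omega:\dist(x,\partial\Omega)<2d\}$. We first show that $u$ is not concentrated in $S$ when $d$ is a small multiple of $1/\mu$.

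Let $P$ be the Fourier multiplier $\vartheta(\xi/\beta\mu)$, where $\vartheta\in C_c^\infty$, $0\le\vartheta\le1$ and $\vartheta=1$ on $B_1$. By Lemma~\ref{lem:freq}, $\|Pu\|\ge1/2$. The kernel of $P$ is bounded by $C\mu^n(1+\mu|x-y|)^{-n-1}$, and $|S\cap B_\ell(x)|\le Cd\,\ell^{n-1}$ for $\ell\ge d$. Schur's test therefore gives $\|P\mathbf 1_S\|^2\le C\mu d$ for $d\le1/\mu$. With $d=c_1/\mu$ and $c_1$ small, we get
\begin{equation}\label{eq:layer}
\|u\|_{L^2(\Omega\setminus S)}\ge\tfrac14 .
\end{equation}

Let $r$ be a radius for the uniform interior ball condition, and let $K:=\{x\in\Omega:\dist(x,\partial\Omega)\ge r\}$. We may assume $d\le r/2$. Since $\Omega$ is connected, Lemmas~\ref{lem:hol}(i) and~\ref{lem:small} provide $r_1\in(0,r/4)$ such that
\[
|u(z)|\le\varepsilon:=e^{C\mu}\|u\|_{L^1(E)}^\theta\qquad\text{for }z\in\C^n,\ \dist(z,K)\le r_1 .
\]
Suppose that $\ln\varepsilon\le-M\mu\ln\mu$, with $M$ large. A point $x\in\Omega\setminus(S\cup K)$ has the form $x_0+\tau e$, with $B_r(x_0)\subset\Omega$ and $0<\tau\le r-2d$. In particular $x_0\in K$. If $\tau\le r_1$, then $|u(x)|\le\varepsilon$.

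Otherwise put $F(\zeta):=u(x_0+\zeta e)$ and $\delta:=r-d-\tau\ge c_1/\mu$. By Lemma~\ref{lem:hol}(ii),
\[
\ln|F|\le C\ln\mu+C\mu|\Im\zeta|\qquad\text{on }|\zeta|=r-d .
\]
Let $H\ge0$ be the Poisson integral of this majorant in the disc $|\zeta|<r-d$. Then
\[
H(\tau)\le C\ln\mu+C\mu\delta\ln(C/\delta)\le C\delta\mu\ln\mu .
\]
The maximum principle for $\ln|F|-H$ in the annulus $r_1<|\zeta|<r-d$ gives
\[
\ln|u(x)|\le H(\tau)+\frac{\ln((r-d)/\tau)}{\ln((r-d)/r_1)}\,\ln\varepsilon\le(C-cM)\,\delta\mu\ln\mu .
\]
Since $\delta\mu\ge c_1$, this contradicts \eqref{eq:layer} once $M$ is a large enough constant. Hence $\varepsilon>e^{-M\mu\ln\mu}$, which proves (ii).
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:nodal}]
The first estimate is Theorem~\ref{thm:spec}(i) with $L_\Omega\phi=\lambda\phi$.

For the second we use Jensen's formula, as in \cite{DF}. We may assume that $\phi$ is real and $\|\phi\|=1$. By compactness it suffices to work near one point, say the origin, with $B_r\subset\Omega$. Let $\delta:=r/100$, and let $\eta>0$ be small depending on $n$. By the first estimate, there are points $p_i\in B_{\eta\delta}(\delta e_i)$, $1\le i\le n$, with $|\phi(p_i)|\ge e^{-C\mu}$.

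By Lemma~\ref{lem:hol}(i) and Jensen's formula in $|\zeta|<4\delta$, each function $\zeta\mapsto\phi(p_i+\zeta e)$ has at most $C\mu$ zeros in $|\zeta|\le2\delta$. So every ray from $p_i$ meets $Z:=\{\phi=0\}\cap B_{\eta\delta}$ at most $C\mu$ times. The set $Z$ is $(n-1)$-rectifiable, because $\phi$ is analytic and does not vanish identically in $B_r$. Moreover, $\max_i|\nu\cdot(x-p_i)|\ge c\delta$ for all $x\in Z$ and all unit vectors $\nu$. The area formula for the radial projections from $p_1,\dots,p_n$ now gives $\mathcal H^{n-1}(Z)\le C\mu$.

It remains to prove optimality. Let $\Omega=B_1$, $n\ge2$ and $P_\ell(x):=\Re(x_1+ix_2)^\ell$. The functions $g(|x|)P_\ell(x)$ form a reducing subspace for $L_\Omega$. It contains $w(x)=\chi(|x|)P_\ell(x/|x|)$, for a fixed nonzero $\chi\in C_c^\infty(0,1)$, and $\|\nabla w\|\le C\ell\|w\|$. The function $\Psi$ is increasing and concave on some interval $[t_0,\infty)$. So \eqref{eq:C0} and Jensen's inequality give
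\[
\cE(w,w)\le\big(\Psi(t_0+C\ell^2)+C\big)\|w\|^2\le a(C'\ell)\|w\|^2 .
\]
Thus there is a normalized eigenfunction $\phi=g(|x|)P_\ell(x)$ in $\cV_\mu$ with $\mu=C'\ell$. It vanishes on $\ell$ hyperplanes through the origin, and to order at least $\ell$ at the origin. By Lemma~\ref{lem:hol}(i) and the Schwarz lemma, $|\phi(x)|\le e^{C\mu}(8|x|)^\ell$ in $B_{1/8}$. This is at most $e^{-\mu}$ on a small fixed ball.
\end{proof}

\section{The Control Problem}

We may assume that all functions of $(x,t)$ in \eqref{eq:heat} are real.

\subsection{Construction of Null Controls}
Let $|D|>0$, and put $D_t:=\{x:(x,t)\in D\}$. By Fubini's theorem there are a ball $B$ as in \eqref{eq:interp}, a number $\gamma>0$ and a set $J\subset(0,T)$ of positive measure such that
\[
|D_t\cap B|\ge\gamma\qquad\text{for }t\in J .
\]
We may assume that $J$ lies in an interval of length at most $1$. If $D=E\times(0,T)$ and $T\le1$, we take $J=(0,T)$.

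\begin{lemma}\label{lem:step}
There is $C_1\ge1$, independent of $J$, with the following property. Let $\mu\ge2$, and let $I=(t_1,t_2)\subset(0,T)$ satisfy $|I|\le1$ and $|I\cap J|\ge1/\mu$. For every $y\in L^2(\Omega)$ there is a control $f$ on $D\cap(\Omega\times I)$ such that the solution with $u(t_1)=y$ satisfies
\[
u(t_2)\perp\cV_\mu,\qquad\|f\|_\infty+\|u(t_2)\|\le e^{C_1\mu}\|y\| .
\]
\end{lemma}

\begin{proof}
For $\varphi\in\cV_\mu$ put
\[
w(t):=e^{-(t_2-t)L_\Omega}\varphi,\qquad N:=\int_I\|w(t)\|_{L^1(D_t)}\,dt .
\]
We claim that
\begin{equation}\label{eq:obs}
\|w(t_1)\|\le e^{C\mu}N .
\end{equation}
Let $h:=e^{-C_2\mu}$, with $C_2\ge1$ to be fixed. Divide $I$ into equal intervals of length between $h/2$ and $h$. One of them meets $J$ in measure at least $h/(2\mu)$. By Chebyshev's inequality it contains times $t',t''\in J$ such that
\[
\frac h{8\mu}\le t''-t'\le h,\qquad\|w(t)\|_{L^1(D_t)}\le\frac{4\mu N}h\quad\text{for }t=t',t'' .
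\]
We have $w'=L_\Omega w$, and $L_\Omega$ has norm at most $C\mu^2$ on $\cV_\mu$. Therefore $\|w(t'')\|\le C\|w(t')\|$ and
\[
\Big\|L_\Omega w(t')-\frac{w(t'')-w(t')}{t''-t'}\Big\|\le C\mu^4h\|w(t')\| .
\]
Thus \eqref{eq:ucp2} with $\omega=B$ yields, with $C$ independent of $C_2$,
\[
\|w(t')\|\le e^{C\mu}h^{-1}\big(\|w(t')\|_{L^2(B)}+\|w(t'')\|_{L^2(B)}\big)+e^{C\mu}h\|w(t')\| .
\]
We fix $C_2$ so that the last term can be absorbed. Then \eqref{eq:interp}, applied at the times $t'$ and $t''$, gives $\|w(t')\|\le e^{C\mu}N^\theta\|w(t')\|^{1-\theta}$. Since $\|w(t_1)\|\le e^{C_0}\|w(t')\|$, the claim follows.

By \eqref{eq:obs} and the Hahn--Banach theorem, there is $f$ with $\|f\|_\infty\le e^{C\mu}\|y\|$ and
\[
\int_I\int_{D_t}fw\,dx\,dt=-\langle y,w(t_1)\rangle\qquad\text{for all }\varphi\in\cV_\mu .
\]
This says that $u(t_2)\perp\cV_\mu$. Duhamel's formula gives the bound on $u(t_2)$.
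\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:control}(i)]
Let $\mu_j:=2^j\mu_0$ and $\tau_j:=C_3\mu_j/a(\mu_j)$. Here $C_3\ge5C_1$ is so large that $C_3\mu/a(\mu)\ge1/\mu$ for all $\mu\ge2$. Since $a(2r)\le Ca(r)$ for $r\ge2$,
\[
\sum_{j\ge0}\tau_j\le C\int_{\mu_0}^\infty\frac{dr}{a(r)} .
\]
By \eqref{eq:muntz} we can choose $\mu_0\ge2$ with $2\sum_j\tau_j<|J|$. Then there are times $t_0<t_0'<t_1<t_1'<\cdots$ in $[\inf J,\sup J]$ with
\[
|J\cap(t_j,t_j')|=|J\cap(t_j',t_{j+1})|=\tau_j .
\]
On $(t_j,t_j')$ we use the control of Lemma~\ref{lem:step} with $\mu=\mu_j$. At all other times we put $f=0$. Since $u(t_j')\perp\cV_{\mu_j}$ and $t_{j+1}-t_j'\ge\tau_j$,
\[
\|u(t_{j+1})\|\le e^{-\tau_ja(\mu_j)}e^{C_1\mu_j}\|u(t_j)\|\le e^{-4C_1\mu_j}\|u(t_j)\| .
\]
Hence $e^{C_1\mu_j}\|u(t_j)\|$ is nonincreasing in $j$, and so $\|f\|_\infty\le e^{C_1\mu_0+C_0T}\|u_0\|$. Moreover, $u(t_j)\to0$. By continuity $u$ vanishes at the time $\lim t_j\le T$, and therefore $u(T)=0$. When $J=(0,T)$, the choice of $\mu_0$ gives the stated cost.
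\end{proof}

\subsection{Failure of Null Controllability}

\begin{proof}[\bf Proof of Theorem~\ref{thm:control}(ii)]
Let $B=B_r$. Choose a nonzero $u_0\ge0$ in $C_c^\infty(\{r/3<|x|<r/2\})$, and suppose that $u(T)=0$ for some $f\in L^2(D)$. Since $u_0\in\cH_0(\Omega)$, we have $u\in H^1(0,T;L^2)$. The distribution $h:=\partial_tu+Lu$ belongs to $L^2(0,T;H^{-2}(\R^n))$ and vanishes in $B_r$.

We convolve $u$, $u_0$ and $h$ in $x$ with a nonnegative mollifier supported in $B_{r/6}$, and keep the same names. Then $u$ is smooth in $x$ with compact support, and $h\in L^2(0,T;L^2(\R^n))$ vanishes in $B_{5r/6}$. The function $u_0\ge0$ is nonzero and supported in $\{r/6\le|x|\le2r/3\}$.

\smallskip\noindent\emph{Step 1: an auxiliary holomorphic function.}
For $\Re\zeta>0$ define
\[
F(\zeta):=(2\pi)^{-n/2}\int_0^Te^{-(T-t)a(\zeta)}\int_{\R^n}\frac{a(|\xi|)-a(\zeta)}{|\xi|^2-\zeta^2}\,\widehat u(t,\xi)\,d\xi\,dt .
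\]
By \eqref{eq:stieltjes} and \eqref{eq:abs}, $F$ is holomorphic. For $\Re\zeta\ge1$ we have $|\kappa^2+\zeta^2|\ge c(1+\kappa^2)|\zeta|^{-2}$, so
\begin{equation}\label{eq:F1}
|F(\zeta)|\le C|\zeta|^2\max\{1,e^{-T\Re a(\zeta)}\},\qquad\Re\zeta\ge1 .
\end{equation}
For $\Im\zeta>0$ put $R_\zeta q:=[(-\Delta-\zeta^2)^{-1}q](0)$. We integrate by parts in $t$ and use $u(T)=0$ to obtain
\begin{equation}\label{eq:F2}
F(\zeta)=e^{-Ta(\zeta)}R_\zeta u_0+\int_0^Te^{-(T-t)a(\zeta)}R_\zeta h(t)\,dt .
\end{equation}
If $q$ vanishes in $B_b$ and $\Im\zeta\ge1$, then \eqref{eq:bessel} gives
\begin{equation}\label{eq:R}
|R_\zeta q|\le C|\zeta|^Ce^{-b\Im\zeta}\|q\| .
\end{equation}
Consequently, on any set where $\Re\zeta\ge1$ and $\Re a(\zeta)\ge-C$, the function $F$ is polynomially bounded and satisfies
\begin{equation}\label{eq:F3}
|F(\zeta)|\le C|\zeta|^Ce^{-r\Im\zeta/6}\qquad\text{for }\Im\zeta\ge1 .
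\end{equation}

\smallskip\noindent\emph{Step 2: $F$ vanishes identically.}
Let $\Phi\not\equiv0$ be holomorphic and polynomially bounded in $\{\Re p\ge p_0\}$, where $p_0>0$. The classical theorem on the logarithmic integral \cite{Koo} states that
\begin{equation}\label{eq:logint}
\int_1^\infty\frac{\ln|\Phi(p_0+iy)|}{y^2}\,dy>-\infty .
\end{equation}
If $s<\frac12$, or $s=\frac12$ and $k=0$, then $\Re a\ge-C$ on $\{\Re\zeta\ge1\}$. By \eqref{eq:F3}, $\Phi=F$ violates \eqref{eq:logint}, so $F\equiv0$.

The remaining case is $s=\frac12$, $k=1$, where $a(\zeta)=2\zeta\ln\zeta$. Let $W$ be the principal branch of the Lambert function, and put $\zeta(p):=e^{W(p)}=p/W(p)$. Then $a(\zeta(p))=2p$ for $\Re p>0$. Uniformly in this half-plane, $W(p)=\ln p-\ln\ln p+o(1)$ as $|p|\to\infty$, and $\Im W(p)$ has the sign of $\Im p$. Therefore, if $\Re p\ge p_0$ with $p_0$ large,
\[
\Re\zeta(p)=\frac{\Re p\,\Re W+\Im p\,\Im W}{|W|^2}\ge\frac{c|p|}{\ln^2|p|}\ge1 .
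\]
In addition, $\Im\zeta(p_0+iy)\sim y/\ln y$ as $y\to+\infty$. Since $\int^\infty dy/(y\ln y)=\infty$, the function $\Phi(p)=F(\zeta(p))$ violates \eqref{eq:logint} by \eqref{eq:F3}. Again $F\equiv0$.

\smallskip\noindent\emph{Step 3: the imaginary axis.}
Multiply \eqref{eq:F2} by $e^{Ta(\zeta)}$ and let $\zeta\to i\kappa$, with $\kappa\ge1$. We obtain
\[
\int_{\R^n}G_\kappa(|x|)u_0(x)\,dx=-\int_0^Te^{ta(i\kappa)}R_{i\kappa}h(t)\,dt .
\]
The left side is at least $c\kappa^{-1}e^{-2r\kappa/3}$. In all the cases considered, the positive part of $\Re a(i\kappa)$ is $o(\kappa)$. So by \eqref{eq:R} the modulus of the right side is at most $e^{-5r\kappa/6+o(\kappa)}$. Letting $\kappa\to\infty$ gives a contradiction.
\end{proof}

\end{document}
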